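\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath}

\newenvironment{dwd}[1][Proof.]{\par\noindent{\bf #1}}{\par\rightline{$\blacksquare$}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{rema}{Remark}
\newtheorem{lema}{Lemma}
\newtheorem{defi}{Definition}

\def\va{\varepsilon}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\R{{\mathbb R}}
\def\ls{\leqslant}
\def\gs{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{\bf Sudakov minoration and Kwapie\'n's decomposition problem for Bernoulli series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the Bernoulli theorem, a Bernoulli series in $\ell_\infty$ splits into a part controlled by a Gaussian series and a part bounded for every choice of signs. Kwapie\'n asked whether this holds in every normed space. We show that it does not, and that the best constant in dimension $d$ is of order $\sqrt{\log d}$. If the span of $n$ coefficients may be enlarged by $m\ls n$ dimensions, the best constant is of order $1+\sqrt{(1-m/n)\log n}$. For $n\times n$ matrices with independent entries it is of order $(\log n)^{1/4}$. We also give a negative answer to Talagrand's question on the Rademacher cotype of operators.
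\end{abstract}

\section{Introduction}

Let $u=(u_i)_{i=1}^n$ be vectors in a real normed space $F$. Let $\va_i$ be independent random signs and $g_i$ independent standard normal variables. We study the quantities
\[
b(u)=\E\Big\|\sum_i\va_iu_i\Big\|,\qquad g(u)=\E\Big\|\sum_i g_iu_i\Big\|,\qquad
s(u)=\max_{\eta_i=\pm1}\Big\|\sum_i\eta_iu_i\Big\|.
\]
The first two are expected suprema of canonical processes indexed by
\[
T=\{(\varphi(u_i))_{i=1}^n:\ \varphi\in F^*,\ \|\varphi\|\ls1\}\subset\R^n,
\]
and the third equals $\sup_{t\in T}\|t\|_1$. The two standard upper bounds on $b(u)$ are combined in
\[
D_F(u)=\inf\{g(v)+s(w):\ u_i=v_i+w_i,\ v_i,w_i\in F\}.
\]
\begin{rema}\label{easy}
We always have $b(u)\ls\sqrt{\pi/2}\,D_F(u)$.
\end{rema}
\begin{dwd}
Clearly $b(u)\ls b(v)+s(w)$. Since $g_i$ has the law of $\va_i|g_i|$, Jensen's inequality gives $g(v)\gs\sqrt{2/\pi}\,b(v)$.
\end{dwd}
Kwapie\'n's problem asks whether there is a universal constant $K$ such that, for every $F$ and $u$,
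\begin{equation}\label{kw}
D_F(u)\ls K\,b(u).
\end{equation}
Let us recall where the question comes from.
\smallskip

\noindent
The theory of lower bounds for $g(u)$ starts with the minoration of Sudakov \cite{Sud} from 1969, and it was completed by Talagrand \cite{T87} in 1987. In 1976 Maurey and Pisier \cite{MP} proved that $g$ and $b$ are comparable exactly in the spaces of finite cotype. There \eqref{kw} holds with $w=0$ and a constant depending on the space. In 2014 Bednorz and Lata{\l}a \cite{BL} proved the Bernoulli conjecture, which gives \eqref{kw} for $F=\ell_\infty$. Their paper closes with open questions, among them that of Kwapie\'n. Every space embeds into some $\ell_\infty(I)$, so the issue is whether $v_i$ and $w_i$ can be kept inside $F$. Talagrand \cite[Section 19.1]{TB} lists \eqref{kw} as a research problem, together with a question on the cotype of operators to which \eqref{kw} would give a positive answer. In 2026 the decomposition theorem was extended to independent variables with log-concave tails \cite{HWW}, and the minoration to unconditional log-concave vectors \cite{BMM}. These results concern the index set and do not address linearity of the decomposition. To our knowledge both problems have remained open.
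\smallskip

\noindent
We answer both in the negative and find the exact order of the loss. Our construction bears some resemblance to Bednorz's proof \cite{Bed} of Sudakov minoration for products of radial-type measures. There the problem is reduced to cube-like sets with thin supports, and each point is split into a small and a large part, which are treated by different methods. Such a split is not linear in $t$, whereas \eqref{kw} demands a linear one. We build index sets with three features:
\begin{enumerate}
\item a cube-like part with large coefficients;
\item a flat part with small coefficients;
\item a common linear span.
\end{enumerate}
Their roles are as follows.
\smallskip

\noindent 1) On the cube-like part, Sudakov minoration forces the Gaussian term to be negligible. Only the classical Gaussian minoration is needed for this.
\smallskip

\noindent 2) Points of the flat part have a very large $\ell_1$ norm, so there the other term is negligible.
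\smallskip

\noindent 3) Each part spans $\R^n$, and a trace can be computed on either of them. Thus both terms have small trace, although they add up to the identity.
\smallskip

\noindent
We write $\lesssim,\gtrsim,\simeq$ for comparisons up to universal constants, and $C,c$ for such constants. A subscript $q$ allows dependence on $q$. Standard facts on random series, such as the contraction principle and Khinchine's inequality, can be found in \cite{LT}.

\section{Results}

The first result answers Kwapie\'n's question. All suprema of ratios below are taken over nonzero sequences.
\begin{theo}\label{th-dim}
For every $d\gs2$,
\[
\sup\Big\{\frac{D_F(u)}{b(u)}:\ \dim F\ls d,\ u\mbox{ a finite sequence in }F\Big\}\simeq\sqrt{\log d}.
\]
In particular, \eqref{kw} does not hold with a universal constant.
\end{theo}
One may try to repair \eqref{kw} by enlarging the space. Suppose that $u_1,\ldots,u_n$ span $F$. Let $D^{(m)}(u)$ be the infimum of $D_E(u)$ over all normed spaces $E$ that contain $F$ isometrically and satisfy $\dim E/F\ls m$. Let $K(n,m)$ be the supremum of $D^{(m)}(u)/b(u)$ over all such $F$ and $u$. The Bernoulli theorem says that $K(n,n)\lesssim1$, and Kwapie\'n's problem concerns $K(n,0)$. Our main result covers the whole range.
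\begin{theo}\label{th-main}
For all $n\gs1$ and $0\ls m\ls n$,
\[
K(n,m)\simeq1+\sqrt{\Big(1-\frac mn\Big)\log n}.
\]
\end{theo}
So a bounded constant may require $n-O(n/\log n)$ new dimensions, almost one for each coefficient. The proof has four steps.
\begin{enumerate}
\item The spaces. We put coordinate functionals and flat functionals into one dual ball, with a scaling that keeps $b(u)\ls3$. A Hadamard matrix already gives Theorem \ref{th-dim}.
\item Small coefficients. On any subspace of $\R^n$ which the second term maps into $F$, its trace is at most $Cn^{3/4}\sqrt{\log n}\,s(w)$.
\item Large coefficients. By Sudakov minoration, the Gaussian term is a matrix of rank at most $\sqrt n$ plus a matrix with short rows. Comparing traces gives the lower bound.
\item Saving dimensions. We move signed block averages of the coefficients into the Gaussian term. Each block saves one dimension in the Bernoulli theorem, and the cost matches the lower bound.
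\end{enumerate}
We turn to Talagrand's question. For an operator $S$ between Banach spaces and $2\ls q<\infty$, let $C^r_q(S)$, $C^g_q(S)$ and $\pi_{q,1}(S)$ be the least constants $A$ such that, for all finite sequences $x$, the number $(\sum_i\|Sx_i\|^q)^{1/q}$ is at most $Ab(x)$, $Ag(x)$ and $As(x)$ respectively. The question in \cite[Section 19.1]{TB} is whether always
\[
C_q^r(S)\lesssim\max\{C_q^g(S),\pi_{q,1}(S)\}.
\]
This is true for operators defined on $\ell_\infty^N$, see \cite{MT,TB}. In general it fails, even for identity operators.
\begin{theo}\label{th-cot}
Let $n\gs2$ be a power of $2$. There is an $n$-dimensional space whose identity $I$ satisfies, for every $2\ls q<\infty$,
\[
C_q^r(I)\gtrsim_q\sqrt{\log n}\,\max\{C_q^g(I),\pi_{q,1}(I)\}.
\]
The order $\sqrt{\log n}$ is the largest possible. For each such $q$ there is an operator $S$ on a subspace of $c_0$ with $C_q^g(S)<\infty$, $\pi_{q,1}(S)<\infty$ and $C_q^r(S)=\infty$.
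\end{theo}
The failure of \eqref{kw} also occurs in classical spaces. Let $M_n$ be the space of $n\times n$ matrices with the operator norm and let $e_{ij}$ be the matrix units. For $a\in M_n$ put $u^a=(a_{ij}e_{ij})_{i,j\ls n}$, so that $b(u^a)=\E\|(\va_{ij}a_{ij})\|$.
\begin{theo}\label{th-mat}
For every $n\gs2$,
\[
\sup_{a\in M_n}\frac{D_{M_n}(u^a)}{b(u^a)}\simeq(\log n)^{1/4}.
\]
\end{theo}
For arbitrary series in $M_n$, Theorems \ref{th-dim} and \ref{th-mat} place the best constant between $c(\log n)^{1/4}$ and $C(\log n)^{1/2}$. We do not determine its order. The last result settles the version of the problem for infinite series.
\begin{theo}\label{th-inf}
For a Banach space $E$ the following are equivalent:
\begin{enumerate}
\item $E$ has finite cotype;
\item whenever $\sum_i\va_iu_i$ converges a.s. in $E$, one can write $u_i=v_i+w_i$, with $v_i,w_i$ in the closed linear span of $(u_j)$, so that $\sum_ig_iv_i$ converges a.s. and $\sum_iw_i$ converges unconditionally.
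\end{enumerate}
\end{theo}

\section{Cube-like sets and flat sets}

We begin with two known facts, whose proofs are short. The first reduces a Gaussian process to a cube-like set with disjoint supports, by the usual averaging over signs.
\begin{lema}\label{diag}
Let $x=(x_i)$ be a finite sequence in $\ell_\infty^N$ and let $I_1,\ldots,I_N$ be disjoint sets of indices. Put $\sigma_j=(\sum_{i\in I_j}x_i(j)^2)^{1/2}$, and let $(\sigma_k^*)$ be the nonincreasing rearrangement of $(\sigma_j)$. Then
\[
g(x)\gtrsim\sigma_k^*\sqrt{\log(k+1)},\qquad1\ls k\ls N.
\]
\end{lema}
\begin{dwd}
Take independent signs $\delta_0,\ldots,\delta_N$, independent of $(g_i)$. Set $\delta(i)=\delta_j$ for $i\in I_j$, and $\delta(i)=\delta_0$ for the remaining indices. By symmetry and Jensen's inequality in $\delta$,
\[
g(x)=\E\max_{1\ls j\ls N}\Big|\delta_j\sum_i\delta(i)g_ix_i(j)\Big|
\gs\E\max_{1\ls j\ls N}\Big|\sum_{i\in I_j}g_ix_i(j)\Big|.
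\]
The last sums are independent and have variances $\sigma_j^2$. It remains to use $\E\max_{j\ls k}|g_j|\gtrsim\sqrt{\log(k+1)}$.
\end{dwd}
\begin{lema}\label{comp}
If $\dim F\ls d$ and $d\gs2$, then $g(u)\lesssim\sqrt{\log d}\,b(u)$ for every finite sequence $u$ in $F$.
\end{lema}
\begin{dwd}
Let $M=\sqrt{8\log d}$ and $\xi_i=g_i1_{|g_i|>M}$. Then $\E\xi_i^2\ls\sqrt3\,\P(|g_i|>M)^{1/2}\lesssim d^{-2}$. An Auerbach basis gives at most $d$ functionals $\varphi_j$ of norm one with $\|x\|\ls\sum_j|\varphi_j(x)|$. By Khinchine's inequality,
\[
\E\Big\|\sum_i\xi_iu_i\Big\|\lesssim\frac1d\sum_j\Big(\sum_i\varphi_j(u_i)^2\Big)^{1/2}\lesssim b(u).
\]
The contraction principle gives $\E\|\sum_i(g_i-\xi_i)u_i\|\ls Mb(u)$.
\end{dwd}
We now define the spaces.
\begin{defi}\label{space}
Let $\Theta=(\theta_j)_{j=1}^N$ be a list of Euclidean unit vectors in $\R^n$, and let $\lambda=\sqrt{\log(2N)}$. The space $F(\Theta)$ is $\R^n$ with the norm
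\[
\|x\|=\max\Big\{\|x\|_\infty,\ \frac1\lambda\max_{j\ls N}|\langle\theta_j,x\rangle|\Big\}.
\]
We denote its standard basis by $e=(e_i)_{i=1}^n$.
\end{defi}
Each variable $\langle\theta_j,\va\rangle$ is subgaussian with parameter one, so $\E\max_j|\langle\theta_j,\va\rangle|\ls\sqrt{2\log(2N)}$. Hence in every space $F(\Theta)$,
\begin{equation}\label{bsmall}
1\ls b(e)\ls3.
\end{equation}
Let $n\gs2$ be a power of $2$ and let $H$ be an orthogonal $n\times n$ matrix with entries $\pm n^{-1/2}$. Let $F_n$ be the space obtained when $\Theta$ is the list of rows of $H$. It is isometric to a subspace of $\ell_\infty^{2n}$, and $\lambda=\sqrt{\log(2n)}\gs1$. The next lemma says that its identity has a small $1$-summing norm. Large subspaces of $\ell_\infty^N$ with this kind of property go back to Figiel and Johnson \cite{FJ}.
\begin{lema}\label{summ}
Every finite sequence $w$ in $F_n$ satisfies $\sum_i\|w_i\|\ls2\lambda\sqrt n\,s(w)$.
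\end{lema}
\begin{dwd}
For each functional $\varphi$ we have $\sum_i|\varphi(w_i)|\ls\|\varphi\|s(w)$. Summing over the coordinate functionals, and then over the rows of $H$, we get
\[
\sum_i\|w_i\|_1\ls n\,s(w),\qquad\sum_i\|Hw_i\|_1\ls n\lambda\,s(w).
\]
The entries of $H$ and $H^{-1}$ have modulus $n^{-1/2}$. Therefore $\|Hx\|_\infty\ls n^{-1/2}\|x\|_1$ and $\|x\|_\infty\ls n^{-1/2}\|Hx\|_1$. It follows that $\sum_i\|w_i\|\ls(\lambda+\lambda^{-1})\sqrt n\,s(w)$.
\end{dwd}
\begin{dwd}[Proof of Theorem \ref{th-dim}.]
The upper bound follows from Lemma \ref{comp} with $w=0$. For the lower bound, choose a power of two $n\in(d/2,d]$ and let $e_i=v_i+w_i$ in $F_n$.

Suppose that $s(w)\ls\sqrt n/(8\lambda)$. By Lemma \ref{summ}, $\sum_i\|w_i\|\ls n/4$. So at least $n/2$ indices satisfy $\|w_i\|\ls1/2$, and for them $v_i(i)\gs1/2$. The norm of $F_n$ dominates $\|\cdot\|_\infty$, so Lemma \ref{diag} with $I_j=\{j\}$ gives $g(v)\gtrsim\sqrt{\log n}$. Consequently
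\begin{equation}\label{Dlarge}
D_{F_n}(e)\gs\min\Big\{\frac{\sqrt n}{8\lambda},\,c\sqrt{\log n}\Big\}\gtrsim\sqrt{\log n}.
\end{equation}
Together with \eqref{bsmall} this proves the theorem.
\end{dwd}
\begin{rema}
A symmetric basis does not restore \eqref{kw}. For every $d\gs2$ there is a norm on $\R^d$, invariant under permutations and changes of signs, in which $K\gtrsim(\log d)^{1/4}$.
\end{rema}
\begin{dwd}
Let $h=\lceil\sqrt{\log d}\,\rceil$ and $\|x\|=\max\{\|x\|_1/d,\|x\|_\infty/\sqrt h\}$. Put $u_{jr}=e_j/\sqrt h$ for $j\ls d$, $r\ls h$. Then $b(u)\ls2$. Given a decomposition $u=v+w$, let $\beta_{jr}=\sqrt h\,w_{jr}(j)$. Apply the functional $d^{-1}\langle\delta,\cdot\rangle$ to $\sum_{j,r}\delta_j\,{\rm sgn}(\beta_{jr})w_{jr}$ and average over the signs $\delta_j$. This gives
\[
s(w)\gs\frac1{d\sqrt h}\sum_{j,r}|\beta_{jr}|.
\]
If $s(w)\ls\sqrt h/4$, then $h^{-1}\sum_r|\beta_{jr}|\ls1/2$ for at least $d/2$ values of $j$. For these, $\sum_rv_{jr}(j)^2=h^{-1}\sum_r(1-\beta_{jr})^2\gs1/4$. Lemma \ref{diag} then yields $g(v)\gtrsim\sqrt{(\log d)/h}\simeq\sqrt h$.
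\end{dwd}

\section{How to compute cotype}

The same spaces answer Talagrand's question. The bound on the Gaussian cotype of $\ell_\infty^N$ used below is well known, and we derive it from Lemma \ref{diag}.
\begin{dwd}[Proof of Theorem \ref{th-cot}.]
Let $I$ be the identity of $F_n$. Since $\|e_i\|=1$, inequality \eqref{bsmall} gives
\[
C_q^r(I)\gs n^{1/q}/3.
\]
For any finite sequence $x$ we have $\|x_i\|\ls s(x)$. Lemma \ref{summ} thus implies $\sum_i\|x_i\|^q\ls2\lambda\sqrt n\,s(x)^q$, and so
\[
\pi_{q,1}(I)\ls(2\lambda\sqrt n)^{1/q}\lesssim_q\frac{n^{1/q}}{\sqrt{\log n}}.
\]
Now regard $x$ as a sequence in $\ell_\infty^{2n}$. Assign each $i$ to one set $I_j$ for which $\|x_i\|=|x_i(j)|$. Since $q\gs2$, Lemma \ref{diag} gives
\[
\sum_i\|x_i\|^q\ls\sum_{j=1}^{2n}\sigma_j^q
\lesssim_qg(x)^q\sum_{k=1}^{2n}(\log(k+1))^{-q/2}\lesssim_q\frac{n\,g(x)^q}{(\log n)^{q/2}}.
\]
Hence $C_q^g(I)\lesssim_qn^{1/q}/\sqrt{\log n}$, which proves the first claim. Its optimality follows from Lemma \ref{comp}.

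For the last claim, choose powers of two $n_k$ with $\sqrt{\log n_k}\gs4^k$. The $c_0$-sum of the spaces $F_{n_k}$ is a subspace of $c_0$. Let $Q_k$ be its coordinate projections, and put
\[
S=\sum_{k\gs1}2^{-k}n_k^{-1/q}\sqrt{\log n_k}\;Q_k.
\]
The series converges in operator norm. By the triangle inequality, $C_q^g(S)$ and $\pi_{q,1}(S)$ are finite. Restricting $S$ to the $k$-th summand gives $C_q^r(S)\gs2^k/3$ for every $k$.
\end{dwd}

\section{Small coefficients}

We start the proof of Theorem \ref{th-main}. From now on we identify a sequence $(w_i)_{i=1}^n$ in $E$ with the linear map $W:\R^n\to E$ given by $We_i=w_i$. With $G=(g_i)_{i=1}^n$, we have
\[
g(W)=\E\|WG\|,\qquad s(W)=\sup_{\|x\|_\infty\ls1}\|Wx\|.
\]
When $E$ is larger than $F$, only a subspace of $\R^n$ is mapped into $F$, and we cannot choose this subspace. So we need flat vectors that stay flat, on average, after any orthogonal projection.

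We use the standard construction of four-wise independent signs. Let $n\gs8$. Take a field with $2^r$ elements, where $n\ls2^r<2n$. Fix distinct elements $z_1,\ldots,z_n$ and a nontrivial additive character $\chi$, which takes values $\pm1$. Let $\Theta$ be the list of the vectors
\[
n^{-1/2}\big(\chi(f(z_i))\big)_{i=1}^n,
\]
where $f$ runs over all polynomials of degree at most three over the field. Then $N\ls16n^4$ and $\lambda\lesssim\sqrt{\log n}$. Let $\theta$ be chosen uniformly from this list. By polynomial interpolation, any four coordinates of $\sqrt n\,\theta$ are independent random signs. Therefore
\begin{equation}\label{four}
\E\,\theta\theta^{T}=\frac1n{\rm Id},\qquad\E\langle\theta,x\rangle^4\ls\frac3{n^2}\|x\|_2^4 .
\end{equation}
In this section and the next, $F=F(\Theta)$ and $E$ is any normed space containing $F$ isometrically.
\begin{prop}\label{small}
Let $W:\R^n\to E$ be linear. Let $P$ be an orthogonal projection in $\R^n$ such that $WP$ takes values in $F$. Then $WP$, viewed as an $n\times n$ matrix, satisfies
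\[
|\tr(WP)|\ls2\lambda n^{3/4}s(W).
\]
\end{prop}
\begin{dwd}
For $x\in F$ we have $|\langle\theta,x\rangle|\ls\lambda\|x\|$. By the first part of \eqref{four},
\[
|\tr(WP)|=n|\E\langle\theta,WP\theta\rangle|\ls n\lambda\,\E\|WP\theta\|\ls n\lambda\,s(W)\,\E\|P\theta\|_\infty .
\]
By the second part,
\[
\E\|P\theta\|_\infty\ls\Big(\sum_{i=1}^n\E\langle\theta,Pe_i\rangle^4\Big)^{1/4}\ls(3/n)^{1/4}.
\]
\end{dwd}

\section{Large coefficients}

Sudakov minoration \cite{Sud}, \cite[Theorem 3.18]{LT} states that if the points of a finite set $T'\subset\R^n$ are at Euclidean distance at least $\rho$ from each other, then
\[
\E\max_{t\in T'}\langle t,G\rangle\gtrsim\rho\sqrt{\log|T'|}.
\]
We apply it to the Gaussian parts of the points of our cube-like set.
\begin{prop}\label{large}
Let $n\gs8$ and let $M$ be an $n\times n$ matrix with $\E\|MG\|_\infty\ls A$. There is a subspace $Z_0\subset\R^n$ of codimension at most $\sqrt n$ such that every orthogonal projection $P$ with range in $Z_0$ satisfies
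\[
|\tr(MP)|\lesssim A\sqrt{\frac{n\rank P}{\log n}}.
\]
\end{prop}
\begin{dwd}
We may assume $A>0$. Let $\rho=CA/\sqrt{\log n}$ and take a maximal $\rho$-separated subset $T'$ of the rows of $M$. For $C$ large enough, the minoration gives $|T'|\ls\sqrt n$. Replace each row of $M$ by a nearest point of $T'$, and call the resulting matrix $R$. Then $\rank R\ls\sqrt n$, and the Hilbert--Schmidt norm of $M-R$ is at most $\rho\sqrt n$.

Put $Z_0=\ker R$. If the range of $P$ lies in $Z_0$, then $MP=(M-R)P$. Hence
\[
|\tr(MP)|\ls\|M-R\|_{HS}\|P\|_{HS}\ls\rho\sqrt{n\rank P}.
\]
\end{dwd}
\begin{dwd}[Proof of the lower bound in Theorem \ref{th-main}.]
Put $k=n-m$. By Remark \ref{easy}, $K(n,m)\gtrsim1$. So we may assume that $n$ is large and $k\gs n/\log n\gs2\sqrt n$.

Let $\dim E/F\ls m$. Let $U:\R^n\to F$ be the formal identity, which corresponds to the sequence $e$. Suppose that $U=V+W$, where $V$ and $W$ take values in $E$. Extending the coordinate functionals by the Hahn--Banach theorem, we get a contraction $J:E\to\ell_\infty^n$ with $Jx=x$ for $x\in F$. The matrix $M=JV$ satisfies $\E\|MG\|_\infty\ls g(V)$. Let $Z_0$ be the subspace given by Proposition \ref{large}.

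The subspace $W^{-1}(F)$ has codimension at most $m$. Let $P$ be the orthogonal projection onto $Z_0\cap W^{-1}(F)$. Its rank $r$ satisfies $r\gs k-\sqrt n\gs k/2$. Since $WP$ takes values in $F$,
\[
P=JUP=MP+WP.
\]
We take traces and apply Propositions \ref{small} and \ref{large}:
\[
r\lesssim g(V)\sqrt{\frac{nr}{\log n}}+n^{3/4}\sqrt{\log n}\;s(W).
\]
Therefore either $g(V)\gtrsim\sqrt{(k/n)\log n}$, or
\[
s(W)\gtrsim\frac{k}{n^{3/4}\sqrt{\log n}}\gs\frac{n^{1/4}}{(\log n)^{3/2}}\gtrsim\sqrt{\log n}.
\]
In both cases $g(V)+s(W)\gtrsim\sqrt{(k/n)\log n}$. By \eqref{bsmall} this is the required bound.
\end{dwd}

\section{How to save dimensions}

The theorem of Bednorz and Lata{\l}a \cite[Theorem 1.1]{BL} states that for every bounded $T\subset\R^n$ there are sets $T_1,T_2\subset\R^n$ with $T\subset T_1+T_2$ and
\begin{equation}\label{bern}
\E\sup_{t\in T_1}\langle t,G\rangle+\sup_{t\in T_2}\|t\|_1\lesssim\E\sup_{t\in T}\langle t,\va\rangle .
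\end{equation}
Let $u_1,\ldots,u_n$ span an arbitrary normed space $F$, and let $U$ be the corresponding map. Embed $F$ isometrically into $\ell_\infty(B)$, where $B$ is the unit ball of $F^*$. For each $\varphi\in B$, use \eqref{bern} to write
\[
(\varphi(u_i))_i=(v_i(\varphi))_i+(w_i(\varphi))_i,
\]
with the first term in $T_1$ and the second in $T_2$. This defines $v_i,w_i\in\ell_\infty(B)$. Taking $\varphi=0$ shows that $T_1$ contains a point $t_0$ with $\|t_0\|_2\lesssim b(u)$. Also
\[
\E\sup_{t\in T_1}|\langle t,G\rangle|\ls\|t_0\|_2+2\,\E\sup_{t\in T_1}\langle t,G\rangle .
\]
We thus have maps $V,W:\R^n\to\ell_\infty(B)$ with
\begin{equation}\label{dec}
U=V+W,\qquad g(V)+s(W)\lesssim b(u).
\end{equation}
It remains to lower the rank of $W$.
\begin{dwd}[Proof of the upper bound in Theorem \ref{th-main}.]
If $m=n$, take $E=F+W(\R^n)$. Otherwise let $k=n-m\gs1$. Partition $\{1,\ldots,n\}$ into blocks $B_1,\ldots,B_k$, each of size at least $\lfloor n/k\rfloor\gs n/(2k)$. For $\eta\in\{-1,1\}^n$, let $P_\eta$ be the orthogonal projection onto the span of the orthonormal vectors
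\[
f_l=|B_l|^{-1/2}\sum_{i\in B_l}\eta_ie_i,\qquad l\ls k.
\]
Choose $\eta$ uniformly at random. The contraction principle, applied conditionally on the Gaussian variables, gives
\[
\E_\eta\,g(UP_\eta)=\E\Big\|\sum_{l\ls k}\frac{g_l}{\sqrt{|B_l|}}\sum_{i\in B_l}\eta_iu_i\Big\|
\ls\sqrt{\frac{2k}n}\;\E\max_{l\ls k}|g_l|\;b(u).
\]
Hence we can fix $\eta$ so that $P=P_\eta$ satisfies $g(UP)\lesssim\sqrt{(k/n)\log(2k)}\,b(u)$. Define
\[
W'=W({\rm Id}-P),\qquad V'=U-W'=UP+V({\rm Id}-P).
\]
Then $\rank W'\ls n-k=m$. Both maps take values in $E=F+W'(\R^n)$, and $\dim E/F\ls m$.

The map $P$ averages over blocks with signs, so it is a contraction on $\ell_\infty^n$. Thus $s(W')\ls2s(W)$. The vectors $PG$ and $({\rm Id}-P)G$ are independent and centered, so $g(V({\rm Id}-P))\ls g(V)$ by Jensen's inequality. By \eqref{dec},
\[
g(V')+s(W')\lesssim\Big(1+\sqrt{\frac kn\log n}\Big)b(u).
\]
This completes the proof of Theorem \ref{th-main}.
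\end{dwd}

\section{Random matrices}

Let $\sigma(a)$ be the largest Euclidean norm of a row or a column of $a$. We use the Schur test: $\|a\|^2$ is at most the product of the largest $\ell_1$ norm of a row and the largest $\ell_1$ norm of a column. We also need three published results.
\begin{itemize}
\item Bandeira and van Handel \cite[Theorem 3.1]{BvH}: for $a\in M_n$ and $n\gs2$,
\begin{equation}\label{bvh}
\E\|(g_{ij}a_{ij})\|\lesssim\sigma(a)+\max_{i,j}|a_{ij}|\sqrt{\log n}.
\end{equation}
\item Talagrand \cite{T88}: for nonempty $A\subset\{-1,1\}^N$ and $t>0$, with the Euclidean distance,
\begin{equation}\label{conv}
\P\big({\rm dist}(\va,{\rm conv}A)>t\big)\ls e^{-t^2/8}/\P(\va\in A).
\end{equation}
\item Erd\H{o}s and Sachs \cite{ES}: for $d,\ell\gs3$ there is a $d$-regular graph with girth at least $\ell$ and at most $4d^\ell$ vertices.
\end{itemize}
It is known that random signs reduce the norm of a locally sparse $d$-regular graph to about $\sqrt d$, see \cite{BiL,LS}. We give a direct proof of the version we need.
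\begin{lema}\label{graph}
Let $n$ be large and $d=\lfloor\sqrt{\log n}\rfloor$. There is a zero-one matrix $a\in M_n$ with at least $nd/2$ nonzero entries and $b(u^a)\lesssim\sqrt d$.
\end{lema}
\begin{dwd}
Let $r=\lceil\log_2(64d^3)\rceil$. Let $a^0$ be the adjacency matrix of a $d$-regular graph with girth at least $2r+1$ and $h\ls4d^{2r+1}$ vertices. Then $\log h\lesssim(\log d)^2\lesssim d$, and $h\ls n/2$ for large $n$. Regard the support $\Gamma$ of $a^0$ as a bipartite graph between rows and columns. It is a double cover of the original graph, so its girth is also at least $2r+1$.
\smallskip

\noindent{\bf Step 1.} We claim that every matrix $z$ supported on $\Gamma$, with $|z_{ij}|\ls2$ and $\|z\|_{HS}\ls8d$, satisfies $\|z\|\ls7\sqrt d$.

The entries of modulus at most $d^{-1/2}$ form a matrix of norm at most $\sqrt d$. There are at most $64d^3\ls2^r$ other entries, which we call large. A graph of minimal degree at least three and girth at least $2r+1$ has more than $2^r$ edges, as one sees by counting paths of length $r$ from a vertex. So every nonempty subgraph of the graph of large entries has a vertex of degree at most two.

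Remove such vertices one at a time, and assign each edge to the endpoint removed first. This writes the large part of $z$ as $z'+z''$, where $z'$ has at most two nonzero entries in each row and $z''$ at most two in each column. The Schur test gives $\|z'\|,\|z''\|\ls\sqrt{8d}$, and the claim follows.
\smallskip

\noindent{\bf Step 2.} By \eqref{bvh} and Remark \ref{easy}, $\mu=\E\|(\va_{ij}a^0_{ij})\|\lesssim\sqrt d$. Let $A$ be the set of sign patterns on $\Gamma$ whose matrices have norm at most $2\mu$. It has probability at least $1/2$. Each matrix in ${\rm conv}A$ has norm at most $2\mu$ and entries in $[-1,1]$. Step 1 and \eqref{conv} with $t=8d$ give
\[
\P\big(\|(\va_{ij}a^0_{ij})\|>2\mu+7\sqrt d\big)\ls2e^{-8d^2}\ls2n^{-2}.
\]
Let $a$ be block diagonal with $\lfloor n/h\rfloor$ copies of $a^0$, padded with zeros. It has at least $nd/2$ nonzero entries. Every signed block has norm at most $d$. The union bound therefore gives $b(u^a)\ls2\mu+7\sqrt d+2d/n\lesssim\sqrt d$.
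\end{dwd}
\begin{dwd}[Proof of Theorem \ref{th-mat}.]
For the lower bound we may assume that $n$ is large, by Remark \ref{easy}. Take $a$ from Lemma \ref{graph} and let $a_{ij}e_{ij}=v_{ij}+w_{ij}$, with arbitrary $v_{ij},w_{ij}\in M_n$. Let $\alpha_{ij}$ and $\beta_{ij}$ be the $(i,j)$ entries of $v_{ij}$ and $w_{ij}$.

Let $\Delta,\Delta'$ be diagonal matrices with independent random signs $\delta_i,\delta'_j$ on the diagonal. The map $x\mapsto\Delta x\Delta'$ is an isometry of $M_n$, and $\E\,\delta_i\delta'_j\Delta x\Delta'=x_{ij}e_{ij}$. As in Lemma \ref{diag}, Jensen's inequality gives
\[
g(v)\gs\E\|(g_{ij}\alpha_{ij})\|\gs\E\max_{i,j}|g_{ij}\alpha_{ij}|,\qquad
s(w)\gs\|(|\beta_{ij}|)\|\gs\frac1n\sum_{i,j}|\beta_{ij}|.
\]
On the support of $a$ we have $\alpha_{ij}+\beta_{ij}=1$. If at least $nd/4$ entries satisfy $\alpha_{ij}\gs1/2$, then $g(v)\gtrsim\sqrt{\log n}\gs d$. Otherwise at least $nd/4$ entries satisfy $\beta_{ij}\gs1/2$, and $s(w)\gs d/8$. Hence $D_{M_n}(u^a)/b(u^a)\gtrsim\sqrt d\simeq(\log n)^{1/4}$.

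For the upper bound we split the entries into small and large ones, as is done in \cite{BvH} to recover Seginer's bound \cite{Seg}. Let $a\neq0$ be arbitrary. Put $\sigma=\sigma(a)$, so that $\sigma\ls b(u^a)$, and let $\tau=\sigma(\log n)^{-1/4}$. Let $w$ consist of the terms with $|a_{ij}|>\tau$ and $v$ of the remaining ones. Every row and column of the large part has $\ell_1$ norm at most $\sigma^2/\tau$. Thus $s(w)\ls\sigma(\log n)^{1/4}$. By \eqref{bvh}, $g(v)\lesssim\sigma+\tau\sqrt{\log n}\lesssim\sigma(\log n)^{1/4}$.
\end{dwd}

\section{Infinite series}

We use two theorems of Maurey and Pisier \cite{MP}, see also \cite[Chapter 9]{LT}. In a space of finite cotype, a.s. convergence of $\sum_i\va_iu_i$ implies that of $\sum_ig_iu_i$. A Banach space without finite cotype contains a $2$-isomorphic copy of $\ell_\infty^N$ for every $N$.
\begin{dwd}[Proof of Theorem \ref{th-inf}.]
If $E$ has finite cotype, take $w=0$. Suppose that it does not. Then no closed subspace of finite codimension has finite cotype, so each such subspace contains $2$-isomorphic copies of all the spaces $F_n$.

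Fix powers of two $n_k$ with $\sqrt{\log n_k}\gs4^k$, and numbers $\gamma_k>1$ with $\prod_k\gamma_k\ls2$. Following Mazur's construction of basic sequences, we choose $E_k\subset E$, $2$-isomorphic to $F_{n_k}$, such that
\[
\|x\|\ls\gamma_k\|x+y\|\qquad\mbox{for }x\in E_1+\ldots+E_{k-1},\ y\in E_k.
\]
To do so, take finitely many functionals of norm one which norm $E_1+\ldots+E_{k-1}$ up to the factor $\gamma_k$, and find $E_k$ in their common kernel. Let $F$ be the closed span of all the $E_k$. The natural projections $Q_k:F\to E_k$ have norm at most $4$.

Let $u^{(k)}$ be the image in $E_k$ of the basis of $F_{n_k}$, scaled so that $b(u^{(k)})=2^{-k}$. By \eqref{bsmall} and \eqref{Dlarge},
\begin{equation}\label{blow}
D_{E_k}(u^{(k)})\gtrsim2^{-k}\sqrt{\log n_k}\gs2^k.
\end{equation}
Let $(u_i)$ be the concatenation of these sequences. Its closed span is $F$. The series $\sum_i\va_iu_i$ converges in $L_1$, and hence almost surely.

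Suppose that $u_i=v_i+w_i$ is a decomposition as in the second condition. An a.s. convergent Gaussian series converges in $L_1$, so $g$ is uniformly bounded on finite subsequences of $(v_i)$. By unconditional convergence, $s$ is uniformly bounded on finite subsequences of $(w_i)$. Applying $Q_k$ to the $k$-th block, we get $\sup_kD_{E_k}(u^{(k)})<\infty$. This contradicts \eqref{blow}.
\end{dwd}

\end{document}
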